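\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dlog}{\,d\log}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
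\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Kodaira vanishing on Quot schemes of curves]{Kodaira vanishing on Quot schemes of curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a smooth projective curve in characteristic $p>0$, we consider the symmetric products, the Quot schemes of finite length quotients of a vector bundle, the unobstructed Quot schemes of higher rank quotients, and the unobstructed moduli spaces of pairs. We show that their de Rham complexes decompose in the sense of Deligne and Illusie. There is no condition relating $p$ to the dimension, the rank or the genus, and the curve is arbitrary. It follows that the Kodaira--Akizuki--Nakano vanishing theorem holds on all of these spaces which are projective. The proof writes the Liouville form in separated variables, which reduces the splitting of the algebra of differential operators to a question on the curve itself.
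\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of Deligne and Illusie \cite{DI} gives an algebraic reason for Kodaira vanishing. If a smooth projective variety $Z$ in characteristic $p$ lifts modulo $p^2$ and has dimension at most $p$, then the Frobenius direct image of its de Rham complex is isomorphic, in the derived category, to the sum of its cohomology sheaves. The Kodaira--Akizuki--Nakano theorem follows from this by an argument of Raynaud. The question of what happens in dimension greater than $p$ was left open in \cite{DI}.

Petrov has shown in \cite{P1} that a lifting does not suffice there, so that the answer depends on the geometry of $Z$. The decomposition is known when the Frobenius itself lifts, for abelian varieties, and, by \cite{P2}, for quasi-Frobenius split varieties. All of these have Kodaira dimension at most zero.

The moduli spaces attached to a curve $C$ are an obvious class on which to ask the question: they lift along with the curve, and their dimensions are unbounded. Mehta and Ramadas \cite{MR} obtained vanishing theorems for moduli of rank two bundles on a generic curve, by Frobenius splitting. That method cannot reach the whole class. If $C$ has genus $g$ and $p<n<g$, the symmetric product $C^{(n)}$ is of general type and of dimension greater than $p$, and to our knowledge Kodaira vanishing was open already in this case.

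We will prove that the de Rham complex decomposes, for every curve and every $p$, on the Quot scheme of length $n$ quotients of any vector bundle, and so in particular on $C^{(n)}$. The same holds on the unobstructed locus of the Quot schemes of quotients of any rank, and on unobstructed moduli spaces of bundles with a section. The precise statements are Theorems \ref{main} and \ref{vanishing}.

We start from the fact that the crystalline differential operators form an Azumaya algebra on the cotangent bundle \cite{BMR}, whose class is given by the Liouville form. Ogus and Vologodsky \cite{OV}, and later Arinkin, C\u ald\u araru and Hablicsek \cite{ACH}, recovered the theorem of \cite{DI} by splitting this algebra on a thickening of the zero section. Bezrukavnikov and Braverman \cite{BB} analysed it on the stack of bundles by means of spectral curves. Section \ref{se2} gives the variant of the splitting argument that we need. The cotangent bundle is replaced by a larger vector bundle mapping onto it, and the splitting only has to be constructed on a dense conical open set, provided that it is algebraic over the completion of an auxiliary base.

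Section \ref{se3} builds two elementary splittings, one on a family of spectral curves and one on a space of matrices. In Section \ref{se4} these are assembled on the moduli space of maps $S\to V$, where $V$ is a fixed bundle and $S$ has the same rank. The link is the separation of variables of Sklyanin \cite{Sk} and of Adams, Harnad and Hurtubise \cite{AHH}; we prove the formula that we use. The last section removes the condition on the ranks and derives the vanishing theorem.

\section{Splitting differential operators}\label{se2}

\subsection{Connections with prescribed $p$-curvature}

We work over an algebraically closed field $k$ of characteristic $p>0$, and $F$ denotes the absolute Frobenius. Some of our auxiliary moduli spaces are (quasi-separated) algebraic spaces, so sheaves are taken in the \'etale topology.

For $Z$ smooth of finite type, $\dR_Z=F_*\Omega_Z^\bullet$ is a complex of $\SO_Z$-modules. The Cartier operator $\Car$ identifies its $i$-th cohomology sheaf with $\Omega^i_Z$. We say that $\dR_Z$ \emph{decomposes} if
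$$\dR_Z\,\simeq\,\bigoplus_i\Omega_Z^i[-i]$$
in the derived category of $\SO_Z$-modules.

\begin{lemma}\label{summand}
Suppose that $\dR_Z$ receives, in the derived category, a morphism from a bounded complex with zero differential, inducing split surjections on the cohomology sheaves. Then $\dR_Z$ decomposes. In particular, this is so if there is a morphism $i:Z\to Z^+$ of smooth spaces such that $\dR_{Z^+}$ decomposes and $i^*\Omega^1_{Z^+}\to\Omega^1_Z$ is a split surjection.
\end{lemma}

\begin{proof}
Compose the given morphism with the splittings. For the second statement, use the natural map $i^*\dR_{Z^+}\to\dR_Z$, which induces $i^*\Omega^j_{Z^+}\to\Omega^j_Z$ on cohomology.
\end{proof}

Now let $Y$ be a Noetherian space over $k$ which has, locally, a finite $p$-basis. Such a space is regular, and Cartier's theorems \cite[Theorems 5.1 and 7.2]{Ka} hold on it with the usual proofs. Let $\cL$ be a line bundle on $Y$ with a flat connection, given locally by $\nabla=d+\omega$. The forms $\dlog f$ are fixed by $\Car$, so $\omega-\Car\omega$ is a global $1$-form.

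\begin{definition}
We call $(\cL,\nabla)$ a \emph{solution} of the $1$-form $\theta$ if $\omega-\Car\omega=\theta$. Equivalently, its $p$-curvature is given by
\begin{equation}\label{pcurv}
\nabla_\xi^p-\nabla_{\xi^{[p]}}\,=\,\theta(\xi)^p .
\end{equation}
\end{definition}

We will use the following properties.
\begin{itemize}
\item Solutions can be pulled back. A tensor product of solutions is a solution of the sum of the forms. Along a finite \'etale map, the norm of a solution of $\theta$ is a solution of $\Tr\theta$.
\item (Cartier descent.) The functor $\cP\mapsto F^*\cP$ is an equivalence between line bundles and solutions of $0$, compatible with pull-back.
\item If $f$ is a unit and $w-w^p=z$, then
\begin{equation}\label{basic}
d-w^p\dlog f\quad\text{is a solution of}\quad z\dlog f .
\end{equation}
Hence every $1$-form has solutions \'etale locally. If $z$ is a topologically nilpotent element of a complete ring, one can take $w=\sum_{e\geq0}z^{p^e}$.
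\end{itemize}

\subsection{A criterion for decomposition}

Let $Z$ be smooth of finite type, and let
\begin{equation}\label{seq}
0\longrightarrow\cN\longrightarrow\cE\longrightarrow\Omega^1_Z\longrightarrow0
\end{equation}
be an exact sequence of vector bundles. Write $N\subset E$ for the total spaces and $\widehat N\subset\widehat E$ for their formal completions along the zero section. Let $\theta$ be the pull-back to $E$ of the Liouville form of $T^*Z$. It restricts to zero on $N$.

\begin{proposition}\label{criterion}
Suppose that $\theta$ has a solution $\cL$ on $\widehat E$ whose restriction to $\widehat N$ is $F^*\cP$, with $\cP$ pulled back from $Z$. Then $\dR_Z$ decomposes.
\end{proposition}

\begin{proof}
After tensoring with $F^*\cP^{-1}$, the restriction of $\cL$ to $\widehat N$ is the trivial connection. Let $T\subset\cE^\vee$ be the tangent bundle of $Z$. Let
$$B=\prod_{i\geq 0}\Sym^i\cE^\vee,\qquad B_0=B/TB$$
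be the sheaves of functions on $\widehat E$ and $\widehat N$. The sheaf $\cD$ of crystalline differential operators on $Z$ is an Azumaya algebra over $\Sym T$, which is embedded by $f\mapsto f^p$ and $\xi\mapsto\xi^p-\xi^{[p]}$ \cite[Section 2.2]{BMR}. Set
$$\cD_B=\cD\otimes_{\Sym T}B,\qquad J=F_*\SO_Z\otimes_{\Sym T}B=F_*\SO_Z\otimes_{\SO_Z}B_0 .$$
We compute $R\sHom_{\cD_B}(J,J)$ in two ways.

As $B$ is flat over $\Sym T$, the Spencer resolution $\cD\otimes\bigwedge^\bullet T$ of the $\cD$-module $\SO_Z$ gives a locally free resolution of $J$ over $\cD_B$. It yields
$$R\sHom_{\cD_B}(J,J)\,\simeq\,\dR_Z\otimes_{\SO_Z}B_0 .$$

Next, let $\cH\subset\cL$ consist of the sections which are horizontal along the fibres of $\widehat E\to Z$, and let $B$ act on $\cH$ through $p$-th powers. The form $\theta$ kills vertical vectors. By \eqref{pcurv} and relative Cartier descent, $\cH$ is an invertible module over $F_*\SO_Z\otimes_{\SO_Z}B$, and so is locally free of finite rank over $B$. A vector field $\xi$ on $Z$ acts on $\cH$ by $\nabla_{\tilde\xi}$, for any local lift $\tilde\xi$. By \eqref{pcurv}, the operator $\xi^p-\xi^{[p]}$ acts as the element $\xi$ of $T\subset B$. Thus $\cH$ is a $\cD_B$-module, and it is locally projective because $\cD_B$ is Azumaya over $B$.

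Restriction identifies $\cH/T\cH$ with the sheaf of fibrewise horizontal sections of $\cL|_{\widehat N}$, since it takes a local generator to a local generator. This is $\cD$-linear, as the lifts $\tilde\xi$ can be taken tangent to $N$. So $\cH/T\cH\simeq J$, and the Koszul complex $\cH\otimes\bigwedge^\bullet T$ is a second locally projective resolution of $J$. Since $T\subset B$ kills $J$, applying $\sHom_{\cD_B}(-,J)$ to it gives a complex with zero differential.

Finally, $\SO_Z$ is a direct summand of $B_0$, so $\dR_Z$ is a direct summand of $\dR_Z\otimes B_0$. Lemma \ref{summand} applies.
\end{proof}

\subsection{Conical open sets}

Let $A$ be an affine space, and let $R$ be its completed local ring at the origin. For a space $W$ over $A$, we write $W_R=W\times_A\Spec R$. The coordinates of $A$ are a $p$-basis of $R$. So if $W$ is smooth of finite type over $k$, then $W_R$ is Noetherian, and \'etale coordinates on $W$ give $p$-bases on $W_R$.

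Suppose now that $W$ is a vector bundle over a smooth connected $Z$, and that $W\to A$ is given by functions which are homogeneous of positive degree along the fibres. Then $W$ and $W_R$ have the same completion $\widehat W$ along the zero section. Let $W^\circ\subset W$ be a nonempty open set which is \emph{conical}, that is, stable under scaling. By flatness, $W^\circ_R$ is dense in $W_R$.

\begin{lemma}\label{extend}
\begin{enumerate}
\item If $\theta$ is a $1$-form on $W$, every solution of $\theta$ on $W_R^\circ$ extends to a solution on $W_R$.
\item Let $\cP$ be a line bundle on $W_R$ which is trivial on $U\cap W_R^\circ$, for some open neighbourhood $U\subset W_R$ of the zero section. Then $\cP|_{\widehat W}$ is pulled back from $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $W_R$ is regular, the line bundle extends. Let $H$ be a prime divisor in the complement of $W^\circ_R$, with local equation $t$. Over the strict henselization at the generic point of $H$ there is a solution $d+\omega'$. By Cartier descent over the fraction field, our connection form is $\omega'+\dlog f$ for some rational function $f$. It is therefore $m_H\dlog t$ plus a regular form, with $m_H$ an integer. After twisting by $\SO(\sum m_HH)$, the connection is regular in codimension one, hence everywhere. It is a solution by density.

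(2) Write $\cP|_U=\SO(\Gamma)$, where $\Gamma$ is supported on the preimage of $W\setminus W^\circ$. We claim that there is a unique conical divisor $\Gamma_0$ on $W$ whose pull-back agrees with $\Gamma$ near the zero section. Uniqueness is clear, so we may work \'etale locally and take $Z$ to be an affine scheme.

Let $H$ be a conical prime divisor of $W$, with homogeneous ideal $\mathfrak p$, and let $z\in H\cap Z$. Filter the local ring of $H_R$ at $z$ by the powers of the ideal of the zero section. The associated graded ring is $\SO_{Z,z}[\xi]/\mathfrak p$, where $\xi$ denotes the fibre coordinates. This is a domain, so the local ring is a domain. Hence $H_R$ is a prime divisor near $z$, and $\Gamma$ has a multiplicity along it, which is locally constant in $z$. The set $H\cap Z$ is the image of $H$ in $Z$, so it is connected, and the multiplicity is constant. This proves the claim.

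The line bundle $\SO(\Gamma_0)$ corresponds to a graded invertible module, which is generated by its part of lowest degree. It is therefore pulled back from $Z$.
\end{proof}

\section{Two model solutions}\label{se3}

\subsection{A model on the spectral curves}\label{se3.1}

Let $C$ be a smooth connected projective curve over $k$, with canonical bundle $K$. Let $D$ be a reduced divisor for which $M=K(D)$ is globally generated. The total space $X$ of $M$ carries a tautological $1$-form $\lambda$, with logarithmic poles over $D$.

Fix $r\geq1$, and let $A$ be the product of $\bigoplus_{i=1}^rH^0(C,M^i)$ with any further affine space. The universal spectral curve is
$$\Sigma=\{y^r+a_1y^{r-1}+\dots+a_r=0\}\,\subset\,X\times A .$$
Let $\Sigma^0\subset\Sigma$ be the locus $y=0$. These are affine bundles over $X$ and $C$ respectively, so both are smooth over $k$. Both are projective over $A$.

\begin{lemma}\label{curve}
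Away from the fibres over $D$, the form $\lambda$ has a solution $\cK$ on $\Sigma_R$ whose restriction to $\Sigma^0_R$ is the trivial connection.
\end{lemma}

\begin{proof}
We first work on the completion $\widehat X$ of $X$ along $C$, with $I$ the ideal of $C$. Cover $C$ by finitely many affine open sets $U_i$ on which $M$ is generated by a form $\dlog t_i$, with each point of $D$ lying in only one $U_i$. Write $\lambda=z_i\dlog t_i$. By \eqref{basic},
$$\omega_i=-\sum_{e\geq1}z_i^{p^e}\dlog t_i$$
gives a solution over $U_i$, with at most logarithmic poles over $D$.

On an overlap, $\omega_i-\omega_j$ is regular, closed, fixed by $\Car$, and a sum of terms of positive weight for the scaling of the fibres. Since $\Car$ divides weights by $p$, it kills the term of lowest weight, which is therefore $du$ for a function $u$ of that weight. Subtracting $\dlog(1+u)$ and repeating, we obtain
$$\omega_i-\omega_j=\dlog G_{ij},\qquad G_{ij}\in1+I .$$
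The coboundary of $(G_{ij})$ has zero differential, so it is the $p$-th power of a \v Cech $2$-cocycle with values in $1+I$. This sheaf has a complete filtration with quotients $M^{-j}$, $j\geq 1$, and $H^2(C,M^{-j})=0$. So the $2$-cocycle is a coboundary, and we can modify the $G_{ij}$ by $p$-th powers to make them a cocycle. This gives a solution on $\widehat X$, with logarithmic poles, whose restriction to $C$ is the trivial connection.

On $\Sigma_R$, a power of $y$ lies in the ideal of the closed fibre. So the completion of $\Sigma_R$ along that fibre maps to $\widehat X$, and we can pull our solution back. By Grothendieck's existence theorem, completion is an equivalence on coherent sheaves over the projective $R$-scheme $\Sigma_R$. Thus the line bundle algebraizes. So does the connection: it is a splitting of the Atiyah sequence with values in $\Omega^1_{\Sigma_R}\otimes\SO(D)$, and this sheaf is coherent. Flatness and the equation $\omega-\Car\omega=\lambda$ hold after completion, hence on the integral scheme $\Sigma_R$. In the same way, the horizontal trivialization over the completion of $\Sigma^0_R$ algebraizes.
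\end{proof}

\subsection{A model for the residues}

Let $\fg$ be the space of $r\times r$ matrices. For $\rho\in\fg$ and a row vector $m$, let $h(\rho,m)$ be the matrix with rows $m,m\rho,\dots,m\rho^{r-1}$. Put $\ell=(1,0,\dots,0)$ and $h=h(\rho,\ell)$, and consider the rational $1$-form
$$\beta_r\,=\,\tr(\rho\,h^{-1}dh)$$
on $\fg$. The induction in the next proof is that of the Gelfand--Cetlin system \cite{GS}.

\begin{lemma}\label{matrix}
The polynomial $\det h\cdot\det\rho$ is squarefree. There is a nonempty conical open set $\fg^\circ\subset\{\det h\neq0\}$ such that $\beta_r$ has a solution on $\fg^\circ\times_\fg\Spec\widehat\SO_{\fg,0}$.
\end{lemma}

\begin{proof}
For $r=1$ we have $h=1$ and $\beta_1=0$. For $r>1$, write
$$\rho=\begin{pmatrix}a&m\\ c&\rho'\end{pmatrix},$$
and let $\alpha_i$ be the upper left entry of $\rho^i$. Then $\ell\rho^i=(\alpha_i,\ \sum_{j<i}\alpha_{i-1-j}\,m\rho'^j)$, so that
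$$h\,=\,\nu\begin{pmatrix}1&0\\0&h'\end{pmatrix},\qquad h'=h(\rho',m).$$
Here $\nu=(\alpha_{i-j})$ is lower unipotent, with all subdiagonal entries equal to $a$.

For generic $\rho'$, the polynomial $\det h=\det h'$ is a product of $r-1$ independent linear forms in $m$. It has no factor depending on $\rho'$ alone, because the matrices without a cyclic vector have codimension at least two. So $\det h$ is squarefree. It does not involve $a$, so it is prime to the irreducible polynomial $\det\rho$.

The only nonzero entries above the diagonal of the companion matrix $h\rho h^{-1}$ are the $1$'s on the superdiagonal. Therefore $\tr(h\rho h^{-1}\,d\nu\,\nu^{-1})=(r-1)\,da$. Let $\ell'=(1,0,\dots,0)$ have length $r-1$. On a dense conical open set, $\rho'$ has distinct eigenvalues and $m=\ell'q$ for a unique invertible matrix $q$ commuting with $\rho'$. Then $h'=h(\rho',\ell')\,q$, and we find
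$$\beta_r\,=\,(r-1)\,a\dlog a\,+\,\beta_{r-1}(\rho')\,+\,\tr(\rho'q^{-1}dq).$$
The first term has a solution by \eqref{basic}, and the second by induction.

For the third, the series $w=\sum_{e\geq0}\rho'^{\,p^e}$ converges over $\widehat\SO_{\fg,0}$. It commutes with $\rho'$ and satisfies $w-w^p=\rho'$. On an \'etale cover, $\rho'$, $q$ and $w$ are simultaneously diagonalizable, with eigenvalues $z_i$, $q_i$ and $w_i$, and
$$\tr(\rho'q^{-1}dq)=\sum_i z_i\dlog q_i,\qquad\tr(w^pq^{-1}dq)=\sum_i w_i^p\dlog q_i .$$
By \eqref{basic}, $d-\tr(w^pq^{-1}dq)$ is a solution of the third term.
\end{proof}

\section{Maps between bundles of the same rank}\label{se4}

\subsection{The moduli spaces}

Fix a vector bundle $V$ on $C$. The pairs $(S,s)$, with $S$ a vector bundle and $s:S\to V$ a homomorphism, form an algebraic stack. Their infinitesimal automorphisms, deformations and obstructions are given by the hypercohomology groups $\bH^0$, $\bH^1$, $\bH^2$ of the complex
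$$\mathcal C\,=\,\big[\sEnd(S)\xrightarrow{\ s\circ\ }\sHom(S,V)\big],$$
placed in degrees $0$ and $1$ (compare \cite[(2.1)]{Th}). The automorphisms of $(S,s)$ are the invertible elements of $1+\bH^0$.

\begin{definition}
We denote by $\cM_V$ the open substack on which $\bH^0=\bH^2=0$. It is a smooth algebraic space, with tangent spaces $\bH^1$.
\end{definition}

If $s$ is injective, then $\bH^i=\Ext^{i-1}(S,V/S)$. So the unobstructed locus of any Quot scheme of $V$ is open in $\cM_V$. In particular, this is so for the whole of the scheme $\Quot_n(V)$ of quotients of length $n$. The latter is irreducible, since successive elementary modifications exhibit it as the image of a tower of projective bundles over $C^n$.

For the rest of this section, $Z\subset\cM_V$ is a connected quasi-compact open subspace on which $S$ has the same rank $r$ as $V$, and which contains a point where $s$ is injective. Let $n$ be the length of the cokernel at this point. At other points of $Z$, the map $s$ may have a kernel.

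Choose a reduced divisor $D$ which avoids the support of that cokernel, and put $M=K(D)$. We take $\deg D$ so large that:
\begin{itemize}
\item $M$ is globally generated, and $r\deg M\geq n$;
\item $H^1(\sHom(V,S\otimes M))=0$ at all points of $Z$ and of $\Quot_n(V)$;
\item $H^1(\sEnd(V)\otimes M(-2x))=0$ for all $x\in C$.
\end{itemize}

\subsection{Covectors and Higgs fields}

The Serre dual of $\mathcal C$ is
$$\mathcal C'=\big[\sHom(V,S\otimes K)\xrightarrow{\ \circ s\ }\sEnd(S)\otimes K\big].$$
On $C\times Z$, let $\cG$ be the cokernel of
\begin{align*}
\sHom(V,S\otimes K)&\longrightarrow\big(\sEnd(S)\otimes K\big)\oplus\sHom(V,S\otimes M),\\
\psi&\longmapsto(\psi s,-\psi).
\end{align*}
This map is injective on each fibre, so $\cG$ is flat over $Z$. There is a triangle $\sHom(V,S\otimes M)\to\cG\to\mathcal C'[1]$, whose outer terms have cohomology on $C$ in degree zero only. Taking direct images to $Z$ gives a sequence of vector bundles as in \eqref{seq}, with fibres
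$$0\longrightarrow\Hom(V,S\otimes M)\longrightarrow H^0(\cG)\longrightarrow\bH^1(\mathcal C)^\vee\longrightarrow0 .$$
We keep the notation $N\subset E$ and $\theta$ of Section \ref{se2}.

A point of $E$ is represented, locally on $C$, by pairs $(\chi,\psi)$. It determines a Higgs field and a collection of matrices,
$$\phi=\chi+\psi s\,\in\,H^0(\sEnd(S)\otimes M),\qquad\rho_x=\Res_x(s\psi)\in\End(V_x)\quad(x\in D).$$
These depend linearly on the point. The characteristic polynomial of $\phi$ and the $\rho_x$ give a map
$$E\longrightarrow A\,=\,\bigoplus_{i=1}^rH^0(M^i)\times\prod_{x\in D}\End(V_x),$$
whose components are homogeneous of positive degree. This is the base $A$ which we use to define $R$ and $\Sigma$.

On $N$ we have $\phi=\psi s$, which has the same characteristic polynomial as $s\psi$. So $N\to A$ factors through
$$\mu:N\longrightarrow\bL=H^0(\sEnd(V)\otimes M),\qquad\psi\longmapsto s\psi .$$
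The map $\mu$ is dominant. Indeed, if $L\in\bL$ has $\det L\neq0$, then $L(V\otimes M^{-1})$ has colength $r\deg M\geq n$ in $V$, and so lies in a subsheaf $S$ of colength $n$. Thus the vector bundle over $\Quot_n(V)$ with fibres $\Hom(V,S\otimes M)$ dominates $\bL$. It is irreducible, and it shares a nonempty open set with $N$.

\subsection{Separation of variables}

Choose a surjection $\ell:V\to P$ onto a line bundle. We use local frames of $V$ in which $\ell$ is the first coordinate. For each $x\in D$, Lemma \ref{matrix} then gives a form $\beta_x$ and an open set $\fg_x^\circ$ in $\End(V_x)$, together with a solution $\mathcal B_x$ of $\beta_x$.

To a point of $E$ we attach the homomorphism
$$\gamma=(\ell s,\,\ell s\phi,\,\dots,\,\ell s\phi^{r-1})\,:\,S\longrightarrow V_0=\bigoplus_{i=0}^{r-1}P\otimes M^i .$$
Let $E^\circ\subset E$ be the conical open set on which $s$ is an isomorphism along $D$, each $\rho_x$ lies in $\fg^\circ_x$, and $\det\gamma$ has only simple zeros, none of them in $D$. These zeros form a finite \'etale cover $\Xi\to E^\circ$. At each of them the kernel of $\gamma$ is a line, which is preserved by $\phi$, by the Cayley--Hamilton theorem. The eigenvalue of $\phi$ on this line defines a morphism $\sigma:\Xi\to\Sigma$ over $A$, avoiding the fibres over $D$.

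Similarly, for $L\in\bL$ put $h(L)=(\ell,\ell L,\dots,\ell L^{r-1}):V\to V_0$. Let $\bL^\circ$ be the conical open set on which each $\Res_xL$ lies in $\fg_x^\circ$, and $\det h(L)\cdot\det L$ has only simple zeros, none of them in $D$. Put $N^\circ=\mu^{-1}(\bL^\circ)$.

\begin{lemma}\label{nonempty}
The set $N^\circ$ is nonempty and is contained in $E^\circ$.
\end{lemma}

\begin{proof}
By Lemma \ref{matrix}, the hypersurface $\det h\cdot\det\rho=0$ in $\fg$ is reduced. So the $1$-jets of maps to $\fg$ along which its equation vanishes to second order form a set of codimension at least two. By the choice of $D$, the space $\bL$ maps onto the space of $1$-jets at each point of $C$. Hence for general $L$ all the zeros are simple. The conditions at the points of $D$ also hold for general $L$. So $\bL^\circ$ is nonempty, and so is $N^\circ$, as $\mu$ is dominant.

On $N$, with $L=s\psi$, we have $\gamma=h(L)\,s$, and $\det s$ divides $\det L$. This gives the inclusion.
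\end{proof}

\begin{proposition}\label{sov}
With a suitable choice of sign in Serre duality, we have on $E^\circ$
\begin{equation}\label{formula}
\theta\,=\,\sum_{x\in D}\rho_x^*\beta_x\,-\,\Tr_{\Xi/E^\circ}\sigma^*\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Fix a tangent vector to $E^\circ$, and let $\delta$ denote the derivative along it, taken in local frames of $S$ and in constant local frames of $V$ and $V_0$. The image of this vector in the tangent space $\Hom(S,V/S)$ of $Z$ is the class of $\delta s$. Away from $D$, the sheaf $\cG$ is $\sEnd(S)\otimes K$, and $V/S$ is supported there. So Serre duality gives
$$\theta\,=\,\sum_{x\notin D}\Res_x\tr(\phi\,s^{-1}\delta s).$$

Put $L=s\phi s^{-1}$ and $h=\gamma s^{-1}$. These are rational homomorphisms between fixed bundles, so $\alpha=\tr(L\,h^{-1}\delta h)$ is a well defined rational differential on $C$. We apply the residue theorem to it.

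At $x\in D$, the field $L$ has at most a simple pole, with residue $\rho_x$, and $h$ is regular and invertible, with value $h(\rho_x,\ell)$. So $\Res_x\alpha=\rho_x^*\beta_x$. Away from $D$ we have, locally,
$$\alpha\,=\,\tr(\phi\,\gamma^{-1}\delta\gamma)-\tr(\phi\,s^{-1}\delta s).$$
The second term contributes $-\theta$. The first has poles only at the zeros $x_j$ of $\det\gamma$. Take a local coordinate $t$ at $x_j$, and let $y_j\,dt$ be the eigenvalue of $\phi$ on $\ker\gamma(x_j)$. The matrix $\gamma^{-1}\delta\gamma$ has at most a simple pole at $x_j$. Its polar coefficient has image in $\ker\gamma(x_j)$, and the trace of this coefficient is the polar coefficient of $\delta\log\det\gamma$, which is $-\delta(t(x_j))$. So the first term has residue $-y_j\,\delta(t(x_j))$ at $x_j$. These residues add up to $-\Tr\sigma^*\lambda$, and \eqref{formula} follows.
\end{proof}

The same computation applies to $\bL^\circ$, with $S=V$, $s=1$ and $\phi=L$. Let $\Xi_1\to\bL^\circ$ be the cover given by the zeros of $\det h(L)$, and let $\sigma_1:\Xi_1\to\Sigma$ be the eigenvalue map. As $\delta s=0$, we obtain
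\begin{equation}\label{formula0}
0\,=\,\sum_{x\in D}\rho_x^*\beta_x\,-\,\Tr_{\Xi_1/\bL^\circ}\sigma_1^*\lambda\qquad\text{on }\bL^\circ .
\end{equation}

\subsection{The decomposition}

\begin{theorem}\label{equal}
Let $Z\subset\cM_V$ be a connected quasi-compact open subspace on which $S$ and $V$ have the same rank, and which contains a point where $s$ is injective. Then $\dR_Z$ decomposes.
\end{theorem}

\begin{proof}
By \eqref{formula} and Lemmas \ref{curve} and \ref{matrix},
$$\cL\,=\,\bigotimes_{x\in D}\rho_x^*\mathcal B_x\,\otimes\,\Nm_{\Xi}(\sigma^*\cK)^{-1}$$
is a solution of $\theta$ on $E_R^\circ$. Extend it to $E_R$ by Lemma \ref{extend}(1). As $\theta$ vanishes on $N$, Cartier descent gives $\cL|_{N_R}=F^*\cP$ for a line bundle $\cP$ on $N_R$. By Proposition \ref{criterion}, it is enough to show that $\cP|_{\widehat N}$ is pulled back from $Z$.

Over $N^\circ$ we have $\gamma=h(L)\,s$, so $\Xi$ is the disjoint union of the zeros of $\det h(L)$ and the zeros of $\det s$.
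\begin{itemize}
\item At a zero of $\det h(L)$, the map $s$ is invertible and conjugates $\phi$ to $L$. This part of $(\Xi,\sigma)$ is the pull-back of $(\Xi_1,\sigma_1)$ by $\mu$.
\item At a zero of $\det s$, we have $\ker\gamma=\ker s$, and $\phi=\psi s$ vanishes on this line. This part of $\Xi$ is mapped by $\sigma$ to $\Sigma^0$, where $\cK$ is the trivial connection.
\end{itemize}
Therefore $\cL|_{N_R^\circ}$ is, with its connection, the pull-back by $\mu$ of
$$\cL_1\,=\,\bigotimes_{x\in D}\rho_x^*\mathcal B_x\,\otimes\,\Nm_{\Xi_1}(\sigma_1^*\cK)^{-1}.$$
By \eqref{formula0}, $\cL_1$ is a solution of $0$ on $\bL_R^\circ$. So $\cL_1=F^*\cP_1$, and $\cP|_{N^\circ_R}\simeq\mu^*\cP_1$.

The scheme $\bL_R$ is regular, so $\cP_1$ extends to a line bundle on it. The extension is trivial on some open neighbourhood $U$ of the origin. Now $\mu$ sends the whole zero section of $N$ to the origin. Thus $\mu^{-1}(U)$ is a neighbourhood of the zero section, and $\cP$ is trivial on $\mu^{-1}(U)\cap N_R^\circ$. Lemmas \ref{nonempty} and \ref{extend}(2) complete the proof.
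\end{proof}

\section{Unequal ranks}\label{se5}

When the ranks differ, we add constant summands to make them equal.

\begin{theorem}\label{main}
Let $V$ be a vector bundle on a smooth projective curve over $k$. Let $Z\subset\cM_V$ be a connected quasi-compact open subspace which satisfies one of the following conditions:
\begin{enumerate}
\item at some point of $Z$, the cokernel of $s$ is a torsion sheaf;
\item at every point of $Z$, the map $s$ is injective.
\end{enumerate}
Then $\dR_Z$ decomposes.
\end{theorem}

\begin{proof}
In each case we construct a morphism $i:Z\to\cM_{V^+}$ with two properties. First, the complex $\mathcal C$ of $Z$ is a direct summand of the pull-back of the corresponding complex of $\cM_{V^+}$, so that the differential of $i$ is a split injection. Second, the image of $i$ lies in a connected component which contains an injective map between bundles of the same rank. Theorem \ref{equal} then applies to a quasi-compact open subspace $Z^+$ of this component which contains that map and $i(Z)$, and Lemma \ref{summand} gives the result.

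(1) Let $c=\operatorname{rank}S-\operatorname{rank}V\geq0$. Take a line bundle $P$ so positive that $\sHom(S,P)$ is globally generated and has no $H^1$, at all points of $Z$. Put $V^+=V\oplus P^{\oplus c}$ and $i(S,s)=(S,(s,0))$. The new complex is
$$\mathcal C\oplus\sHom(S,P^{\oplus c})[-1],$$
which again has $\bH^0=\bH^2=0$. At a point where $s$ has torsion cokernel, $(s,s')$ is injective for general $s':S\to P^{\oplus c}$. It lies in the same component as $(s,0)$, because the open subset of the vector space $\Hom(S,V^+)$ which maps to $\cM_{V^+}$ is connected.

(2) Let $c=\operatorname{rank}V-\operatorname{rank}S\geq0$. Take a very positive line bundle $P$, and put $S'=(P^{-1})^{\oplus(c+1)}$. Let $s':S'\to P$ be given by $c+1$ linearly independent sections of $P^2$. Put $V^+=V\oplus P$ and $i(S,s)=(S\oplus S',\,s\oplus s')$. The new complex is the direct sum of $\mathcal C$ and the three complexes
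\begin{gather*}
[\sEnd(S')\to\sHom(S',P)],\qquad[\sHom(S',S)\to\sHom(S',V)],\\
[\sHom(S,S')\to\sHom(S,P)].
\end{gather*}
These have $\bH^2=0$, because their second terms have no $H^1$. They also have $\bH^0=0$: the first by the independence of the sections, the second because $s$ is injective, and the third because $\Hom(S,S')=0$. Finally, $\sHom(S',V^+)$ is globally generated, so $\Hom(S\oplus S',V^+)$ contains an injective map. We conclude as in (1).
\end{proof}

Condition (1) covers the pairs of \cite{Th}, consisting of a bundle and a nonzero section: one takes $V=\SO_C$ and lets $S$ be the dual of the bundle. Condition (2) covers the unobstructed locus of every Quot scheme of $V$.

\begin{theorem}\label{vanishing}
Let $C$ be a smooth projective curve over an algebraically closed field of any characteristic $p>0$. Let $Z$ be one of the following:
\begin{enumerate}
\item a symmetric product $C^{(n)}$, or more generally $\Quot_n(V)$ for any vector bundle $V$ and any $n$;
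\item a connected component of a Quot scheme of $V$, for quotients of any rank, on which $\Ext^1(S,V/S)=0$ at every point;
\item a connected projective moduli space of pairs without automorphisms or obstructions, that is, a projective variety which is open in $\cM_{\SO_C}$;
\item the moduli space of stable bundles on $C$ of given coprime rank and degree.
\end{enumerate}
Then $\dR_Z$ decomposes, and the Hodge to de Rham spectral sequence of $Z$ degenerates at $E_1$. For every ample line bundle $H$ on $Z$,
$$H^j(Z,\,\Omega^i_Z\otimes H)\,=\,0\qquad\text{for }\ i+j>\dim Z .$$
\end{theorem}

\begin{proof}
In the first three cases, the decomposition is given by Theorem \ref{main}. In the fourth, take a very positive line bundle $P$. The nonzero maps $S\to P$, with $S\in Z$, form an open subspace $Y$ of $\cM_P$ which is a projective bundle $\pi:Y\to Z$. By Theorem \ref{main}, $\dR_Y$ decomposes. The projective bundle formulas give
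$$R\pi_*\dR_Y\simeq\bigoplus_a\dR_Z[-2a],\qquad R\pi_*\Omega^i_Y\simeq\bigoplus_a\Omega_Z^{i-a}[-a],$$
where $a$ runs from $0$ to the relative dimension. So $\dR_Z$ is a direct summand of a complex with zero differential, and Lemma \ref{summand} applies.

The rest is the argument of \cite{DI}. For any line bundle $H$, the projection formula shows that $\dR_Z\otimes H^{-1}$ has terms $F_*(\Omega_Z^i\otimes H^{-p})$. Hence
$$\sum_{i+j=m}h^j(\Omega_Z^i\otimes H^{-1})\,=\,\dim\bH^m(\dR_Z\otimes H^{-1})\,\leq\,\sum_{i+j=m}h^j(\Omega_Z^i\otimes H^{-p}).$$
For $H=\SO_Z$, the equality is the degeneration. For $H$ ample and $m<\dim Z$, iterate the inequality. By Serre's vanishing theorem and duality, the sum for $H^{-p^e}$ is zero when $e$ is large. So the sum for $H^{-1}$ is zero, which is the Serre dual of the assertion.
\end{proof}

The hypothesis in case (2) holds for all the Quot schemes of a very stable bundle $V$, meaning one with no nonzero nilpotent map $V\to V\otimes K$. Indeed, $\Ext^1(S,V/S)$ is dual to $\Hom(V/S,\,S\otimes K)$, and the elements of the latter space are such nilpotent maps.

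\end{document}
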